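\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\MM}{\mathcal M}
\newcommand{\EE}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Conjugacy Growth of Thompson's Group $F$]{Conjugacy Growth of
Thompson's Group $F$: A Prime Geodesic Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the conjugacy classes of Thompson's group $F$ by their length in the
standard generators. We show that there are $2\gamma^n/n$ classes of length
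$n$, up to an exponentially smaller error, where $\gamma=(3+\sqrt5)/2$. In
particular, the conjugacy growth series of $F$ is transcendental. We also prove
a central limit theorem for the exponent sum of a random class.
\end{abstract}

\maketitle

\section{Introduction}
Counting the conjugacy classes of a finitely generated group is the algebraic
counterpart of counting closed geodesics on a manifold. By a theorem of Margulis
\cite{Ma}, a compact negatively curved manifold has about $e^{ht}/ht$ primitive
closed geodesics of length at most $t$. Estimates of the same form are known for
hyperbolic groups \cite{CK,AC} and for groups with contracting elements
\cite{GY}. Away from negative curvature, such estimates are available for a few
families, notably the soluble Baumslag--Solitar groups \cite{CEH}.

In this paper we solve the counting problem for Thompson's group $F$ with its
standard generators. The group $F$ is finitely presented and has exponential
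growth, but it has no non-abelian free subgroup \cite{CFP}, so the methods of
negative curvature do not apply to it. Guba and Sapir \cite{GS2} proved that its
conjugacy growth is exponential. To our knowledge, even the exponential rate has
not been determined before.

Two general conjectures motivate the question. Ciobanu, Evetts and Ho
\cite[Conjectures 26 and 28]{CEH} conjectured that a finitely presented group
which is not virtually abelian has a transcendental conjugacy growth series, and
that the conjugacy and standard growth rates of a finitely presented group are
equal. We prove both statements for $F$ with its standard generators. We do not
treat other generating sets.

\subsection{Results}
Let $|f|$ be the word length of $f\in F$ in the standard generators $x_0,x_1$.
The \emph{length} of a conjugacy class is the least length of one of its
elements. A class is \emph{primitive} if its elements are not proper powers. Let
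$c(n)$ be the number of classes of length $n$, and let $c_{\rm prim}(n)$ be the
number of primitive ones. Throughout,
\[ \gamma=\frac{3+\sqrt5}{2}=2.618\ldots \]

\begin{theorem}\label{thm:main}
There is a constant $\theta<\gamma$ such that
\[ c(n)=\frac{2\gamma^n}{n}+O(\theta^n)
\qquad\text{and}\qquad
c_{\rm prim}(n)=\frac{2\gamma^n}{n}+O(\theta^n). \]
\end{theorem}

The \emph{conjugacy ratio} at radius $n$ is the number of classes of length at
most $n$ divided by the number of elements of length at most $n$, see
\cite{CCM}.

\begin{corollary}\label{cor:main}
With respect to $\{x_0,x_1\}$, the following hold.
\begin{enumerate}
\item The series $\sum_n c(n)z^n$ is transcendental over $\mathbb C(z)$.
\item The conjugacy ratio of $F$ at radius $n$ is $\Theta(1/n)$. In particular,
the conjugacy and standard growth rates are equal.
\end{enumerate}
\end{corollary}

Let $\alpha(f)$ be the exponent sum of $x_0$ in any word for $f$. This is a
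homomorphism to $\Z$, so it is constant on conjugacy classes. Our second result
gives its distribution.

\begin{theorem}\label{thm:clt}
Let $K_n$ be a uniformly random conjugacy class of length $n$. Then
$(|\alpha(K_n)|-\mu n)/\sqrt n$ converges in distribution to $N(0,\sigma^2)$,
where
\[ \mu=\frac{1+\sqrt5}{10}=0.3236\ldots,\qquad
\sigma^2=\frac{34\sqrt5-15}{125}=0.4882\ldots \]
\end{theorem}

\begin{remark}
The proof also describes the classes. All but $O(\theta^n)$ of the classes of
length $n$ consist of maps that move every point of the line in the same
direction. The factor $2$ in Theorem \ref{thm:main} is the choice of direction.
\end{remark}

\subsection{Definitions and Notation}
We use the model of Belk and Brown \cite[Section 3]{BB}. The elements of $F$ are
the increasing piecewise linear homeomorphisms of $\R$ that have finitely many
breakpoints, all dyadic, have powers of $2$ as slopes, and are integer
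translations near $-\infty$ and near $+\infty$. The generators are
\[ x_0(t)=t-1,\qquad
x_1(t)=\begin{cases} t,& t\le0,\\ t/2,& 0\le t\le 2,\\ t-1,& t\ge2.\end{cases} \]
Thus $f(t)=t-\alpha(f)$ near $-\infty$. We compose from left to right, so that
$(fg)(t)=g(f(t))$. This convention affects neither lengths nor conjugacy.

A \emph{forest} is a sequence $(T_i)_{i\in\Z}$ of finite rooted binary trees,
all but finitely many of them trivial. The tree $T_i$ describes a subdivision of
$[i,i+1]$ by repeated halving. Its \emph{carets} are the halvings and its
\emph{leaves} are the resulting intervals. A \emph{diagram} of $f$ consists of a
\emph{bottom} forest and a \emph{top} forest such that $f$ maps each bottom leaf
linearly onto a top leaf. We identify corresponding leaves. The diagram is
\emph{reduced} if no two leaves are siblings in both forests. Every element has
exactly one reduced diagram \cite{BB}, and this is the diagram we always use.

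The \emph{support} of the diagram is the smallest interval of leaves that
contains the tree $T_0$ of each forest and all nontrivial trees. A \emph{space}
is a point $t$ of the domain that separates two consecutive leaves. It is
\emph{bottom-exterior} if $t\in\Z$, \emph{top-exterior} if $f(t)\in\Z$, and a
\emph{cut} if it is both. A space is \emph{active} if the leaf on its right is a
left child in at least one of the forests. Let $k(t)\in\{0,1,2\}$ count how many
of the two numbers $t$ and $f(t)$ are integers $\le0$, and put
\begin{equation}\label{eq:omega}
\omega(t)=\begin{cases}
k(t)&\text{if }k(t)\ge1,\\
2&\text{if $k(t)=0$ and $t$ is active or a cut},\\
0&\text{otherwise.}
\end{cases}
\end{equation}
The following length formula is the only substantial result about $F$ that we
import. It is a simplified form of a theorem of Fordham \cite{Fo}.

\begin{theorem}[{\cite[Section 4.2]{BB}}]\label{thm:BB}
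The length $|f|$ equals the total number of carets in the reduced diagram of
$f$, plus the sum of $\omega(t)$ over the spaces $t$ in the interior of its
support.
\end{theorem}

In \cite{BB} the weights are given by a table of labels
$\mathbf L,\mathbf N,\mathbf R,\mathbf I$. In that notation $k(t)$ is the number
of labels $\mathbf L$ at $t$. When $k(t)=0$, the space is active exactly when it
carries a label $\mathbf N$, and an inactive cut is a space labeled $\mathbf R$
twice.

\subsection{Related Work}
The conjugacy problem in $F$ was solved by Guba and Sapir \cite{GS1}. Belk and
Matucci \cite{BM} gave a solution by annular diagrams and related it to the
Mather invariant of a map without fixed points. Our Proposition
\ref{prop:conj}(2) can be viewed as a special case of that invariant, although
we prove it directly. The idea of bounding conjugacy growth from below by a free
subsemigroup in which conjugates are cyclic shifts appears in \cite{GS2}. What
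is needed here is a free submonoid that also consists of shortest
representatives and meets, up to inversion, almost every class. Exponential
conjugacy growth for Thompson's groups $T$ and $V$ was recently proved in
\cite{EEL}.

The number $\gamma$ first appeared in the work of Guba \cite{Gu}, as a lower
bound for the growth rate of the number of elements of $F$. Elder, Fusy and
Rechnitzer \cite{EFR} obtained the upper bound $2.62167\ldots$ for that rate,
and hence for the conjugacy growth rate, together with numerical evidence in
favor of $\gamma$. Their algorithm reads a diagram from left to right while
keeping a counter for each forest. The pair of walks in Section \ref{sec:walks}
is a version of this encoding.

\subsection{Organization of the Paper and Proof Structure}
\begin{itemize}
\item In Section \ref{sec:monoid} we define a free submonoid $\MM$ of $F$ and
show that the classes meeting $\MM$ correspond to cyclic words, with lengths
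preserved.
\item In Section \ref{sec:walks} we encode diagrams by pairs of walks. The free
generators of $\MM$ become the paths that end when both walks first return to
zero together.
\item Section \ref{sec:proof} contains the estimates. One test function shows
that such returns are frequent, which makes the classes outside
$\MM\cup\MM^{-1}$ negligible. A second, exactly harmonic, function identifies
$\gamma$.
\item Section \ref{sec:clt} proves Theorem \ref{thm:clt}, and Section
\ref{sec:conclusions} lists open problems.
\end{itemize}

\section{Reduction to a Free Submonoid}\label{sec:monoid}
In this section we reduce the counting of conjugacy classes to the counting of
cyclic words.

\begin{definition}
Let $\MM$ be the set of $w\in F$ such that $w(0)\le0$, the map $w$ is a
translation on $(-\infty,0]$, and $w^{-1}$ is a translation on $[0,\infty)$.
\end{definition}

For $w\in\MM$ we have $\alpha(w)=-w(0)$, and we put $\beta(w)=w^{-1}(0)$. Thus
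$w$ maps $[0,\beta(w)]$ onto $[-\alpha(w),0]$ and is a translation on either
side of this interval. If $w\ne1$, then $\alpha(w)$ and $\beta(w)$ are positive
integers, and $w(t)<t$ for all $t$.

A \emph{finite diagram} is a reduced pair of finite sequences of trees, bottom
and top, with the same number of leaves. A \emph{block} is a nonempty finite
diagram with no cut in its interior. Every finite diagram is uniquely a
concatenation of blocks, and every concatenation of blocks is reduced.

\begin{lemma}\label{lem:free}
The set $\MM$ is a free monoid whose basis is the set of blocks. Word length is
additive on $\MM$. For a block $B$, the number of top trees is $\alpha(B)$, and
\begin{equation}\label{eq:block}
|B|=\#\{\text{carets}\}+\alpha(B)
+2\,\#\{\text{active spaces that are not top-exterior}\}.
\end{equation}
\end{lemma}
\begin{proof}
For $w\in\MM$ the points $0$ and $\beta=\beta(w)$ are cuts, and all trees
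outside $[0,\beta]$ are trivial. So $w$ corresponds to a finite diagram with
$\beta$ bottom trees and $\alpha(w)$ top trees. Each finite diagram arises from
exactly one $w$.

Let $u,v\in\MM$. On $[0,\beta(u)]$ the map $uv$ is $u$ followed by a
translation. On $[\beta(u),\beta(u)+\beta(v)]$ it is a translation followed by
$v$. It is a translation on each of the two remaining half-lines. Hence
$uv\in\MM$, and its finite diagram is that of $u$ followed by that of $v$. This
proves freeness.

The support of $w$ is $[0,\beta+1]$, so Theorem \ref{thm:BB} sums over the
spaces in $(0,\beta]$. Exactly $\alpha(w)$ of these are top-exterior, and they
have $k=1$. The others have $k=0$ and are not cuts. Hence \eqref{eq:block} holds
with $w$ in place of $B$, and its right side is additive under concatenation.
\end{proof}

For example, the block with one leaf is $x_0$, of length $1$. The next lemma
says that long elements of $\MM$ absorb anything placed between them.

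\begin{lemma}[Absorption]\label{lem:absorb}
Let $h\in F$, and let $u,v\in\MM$ have at least $|h|+1$ blocks each. Then
$uhv\in\MM$.
\end{lemma}
\begin{proof}
Put $r=|h|+1$. Each of $x_0^{\pm1},x_1^{\pm1}$ moves points by at most $1$, and
is a translation on $(-\infty,0]$ and on $[2,\infty)$. Therefore $h$ translates
$(-\infty,-r]$ into $(-\infty,0]$, and $h^{-1}$ translates $[r,\infty)$ into
$[0,\infty)$.

Since $\alpha(u)\ge r$, the map $u$ translates $(-\infty,0]$ into
$(-\infty,-r]$. Applying $h$ and then $v$, we see that $uhv$ translates
$(-\infty,0]$ into itself. In the same way, $\beta(v)\ge r$ implies that
$v^{-1}h^{-1}u^{-1}$ translates $[0,\infty)$ into itself.
\end{proof}

We need two standard facts about a free monoid \cite[Section 1.3]{Lo}. If
$wm=mw'$ and $w\ne1$, then $w'$ is a cyclic shift of $w$. If $wm=mw$, then $w$
and $m$ are powers of a common word.

\begin{proposition}\label{prop:conj}
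Let $w,w'\in\MM\setminus\{1\}$.
\begin{enumerate}
\item The element $w$ is shortest in its conjugacy class.
\item The elements $w$ and $w'$ are conjugate in $F$ if and only if they are
cyclic shifts of each other as words in the blocks.
\item The element $w$ is a proper power in $F$ if and only if it is a proper
power in $\MM$.
\item The element $w$ is not conjugate to an element of $\MM^{-1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) If $w=hfh^{-1}$, then $N|w|=|w^N|\le N|f|+2|h|$ for all $N\ge1$. Hence
$|w|\le|f|$.

(2) Cyclic shifts are conjugate. Conversely, suppose that $wh=hw'$. For $N>|h|$
the element $m=w^Nhw'^N$ lies in $\MM$ by Lemma \ref{lem:absorb}, and $wm=mw'$.

(3) Suppose that $w=h^d$ with $d\ge2$. For $N>|h|$ the element $m=w^Nhw^N$ lies
in $\MM$ and commutes with $w$. So $w$ and $m$ are powers of some $w_0\in\MM$,
and therefore $h=w_0^j$ for some $j\in\Z$. Since $\alpha(w)>0$, we have $j>0$.
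Thus $h\in\MM$. The converse is clear.

(4) We have $\alpha(w)>0$, while $\alpha\le0$ on $\MM^{-1}$.
\end{proof}

The main step of the paper is to show that the remaining classes are rare.

\begin{theorem}\label{thm:rare}
There is a constant $\theta_0<\gamma$ such that only $O(\theta_0^n)$ elements of
length $n$ fail to be conjugate to an element of $\MM\cup\MM^{-1}$.
\end{theorem}

The proof is given in Section \ref{sec:rare}.

\section{Diagrams as Pairs of Walks}\label{sec:walks}
In this section we write the length of an element as a sum of costs along a pair
of walks. We then split an element into a part that lies in $\MM$ and two ends.

\subsection{The Encoding}
Number the leaves of a finite diagram $1,\dots,m$, and let space $j$ be the one
on the left of leaf $j$. Let $a_j$ and $b_j$ be the numbers of bottom and top
carets whose leftmost descendant leaf is $j$. Put $X_1=Y_1=0$ and
\begin{equation}\label{eq:walk}
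X_{j+1}=\max(X_j-1,0)+a_j,\qquad Y_{j+1}=\max(Y_j-1,0)+b_j.
\end{equation}
This is the usual preorder code of a sequence of binary trees. The possible
bottom forests correspond bijectively to the sequences $(a_j)$ with $X_{m+1}=0$,
and space $j$ is bottom-exterior exactly when $X_j=0$. The same holds for the
top forest and $Y$. Space $j$ is active exactly when $a_j+b_j>0$.

Leaves $j$ and $j+1$ are siblings in the bottom forest exactly when $a_j>0$ and
$a_{j+1}=0$. Being reduced therefore means that if $a_jb_j>0$, then space $j+1$
is active. We record this obligation in a third coordinate.

\begin{definition}
A \emph{state} is a triple $(X,Y,\eps)$ with $X,Y\in\Z_{\ge0}$ and
$\eps\in\{0,1\}$, where $\eps=1$ is allowed only if $X,Y>0$. Write $o=(0,0,0)$.
A \emph{step} from $(X,Y,\eps)$ is a pair $(a,b)\in\Z_{\ge0}^2$, with
$(a,b)\ne(0,0)$ if $\eps=1$. It leads to the state
\[ \bigl(\max(X-1,0)+a,\ \max(Y-1,0)+b,\ \ind_{ab>0}\bigr). \]
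A \emph{path} is a sequence of steps starting from $o$.
\end{definition}

Finite diagrams with $m$ leaves thus correspond to paths of $m$ steps that end
at $o$. Cuts correspond to visits to $o$, and blocks to paths that end at their
first return to $o$.

Each step will be assigned to one of three \emph{zones}. The \emph{cost} of a
step $(a,b)$ is $a+b+\omega$, where $\omega$ depends on the zone and on the
state from which the step is taken, as follows. Here $\chi=\ind_{a+b>0}$.
\[
\begin{array}{c|ccc}
 &\text{left}&\text{middle}&\text{right}\\ \hline
X=0,\ Y=0&2&1&2\\
X>0,\ Y=0&1&1&2\chi\\
X=0,\ Y>0&1&2\chi&2\chi\\
X>0,\ Y>0&2\chi&2\chi&2\chi
\end{array}
\]

\begin{lemma}\label{lem:cost}
\begin{enumerate}
\item The length of a block $B$ is the cost of its path when all steps are in
the middle zone, and $\alpha(B)$ is the number of steps taken from states with
$Y=0$.
\item Let $f(0)\le0$, and let the support of $f$ have $m$ leaves. Let $p$ and
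$q$ be the indices of the spaces $0$ and $f^{-1}(0)$, so that
$1\le p\le q\le m$. Put step $j$ in the left zone if $j\le p$, in the middle
zone if $p<j\le q$, and in the right zone if $j>q$. Then the path of the support
has cost $|f|+2$. This path, together with $p$ and $q$, determines $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) restates \eqref{eq:block}. For part (2), space $j$ has
\[ k=\ind_{X_j=0,\ j\le p}+\ind_{Y_j=0,\ j\le q}, \]
so the table agrees with \eqref{eq:omega}. Space $1$ is the left end of the
support. It contributes $\omega=2$ to the cost but is not counted in Theorem
\ref{thm:BB}. Finally, the path gives the two forests, and $p$ and $q$ locate
their trees $T_0$.
\end{proof}

\subsection{Removing the Central Blocks}
Let $f(0)\le0$. A cut $s$ of $f$ is \emph{central} if $s\ge0\ge f(s)$. Let $\EE$
be the set of $f\in F$ with $f(0)\le0$ that have at most one central cut.

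\begin{lemma}\label{lem:split}
If $f(0)\le0$ and $f$ has a central cut, then $f=gwh$ with $g,h\in\EE$,
$w\in\MM$ and $|f|=|g|+|w|+|h|$.
\end{lemma}
\begin{proof}
Let $s_1\le s_2$ be the first and last central cuts. Define
\[
g(t)=\begin{cases}f(t)-f(s_1),&t\le s_1,\\ t-s_1,&t\ge s_1,\end{cases}
\qquad
h(t)=\begin{cases}t+f(s_2),&t\le0,\\ f(t+s_2),&t\ge0.\end{cases}
\]
Let $w\in\MM$ be the element with $w(t)=f(t+s_1)-f(s_2)$ for
$0\le t\le s_2-s_1$. Checking the ranges $t\le s_1$, $s_1\le t\le s_2$ and
$t\ge s_2$ separately gives $f=gwh$. We have $g(0)\le0$ and $h(0)\le0$. The only
central cut of $g$ is $s_1$, and the only central cut of $h$ is $0$. So
$g,h\in\EE$.

The diagrams of $g,w,h$ are obtained by dividing the diagram of $f$ at $s_1$ and
$s_2$ and padding each piece with trivial trees. So the numbers of carets add
up. If $f$ has support $[\ell,\ell']$, then $\ell\le0\le s_1\le s_2<\ell'$, and
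the supports of $g,w,h$ are
\[ [\ell,s_1+1],\qquad[0,s_2-s_1+1],\qquad[0,\ell'-s_2]. \]
The spaces inside these three supports correspond to the spaces of $f$ in
$(\ell,s_1]$, in $(s_1,s_2]$ and in $(s_2,\ell')$ respectively. The
correspondence preserves $k$ and preserves cuts. It also preserves activity,
except possibly at $s_1$ and $s_2$, where $k\ge1$ and activity does not affect
$\omega$. Theorem \ref{thm:BB} now gives the claim.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
We study the generating functions
\[ P(z,x)=\sum_{\text{blocks }B}z^{|B|}x^{\alpha(B)},\qquad P(z)=P(z,1),\qquad
E(z)=\sum_{f\in\EE}z^{|f|}. \]
The variable $x$ is needed only in Section \ref{sec:clt}. Put
\[ z_0=1/\gamma=0.38196\ldots,\qquad z_1=5/13=0.38461\ldots,\qquad \eta=0.991. \]

\subsection{A Contraction Estimate}
Call a step \emph{exceptional} if it is taken from $o$ in the middle zone.
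Define
\[ \psi(X,Y,\eps)=(7/5)^{X+Y}\,5^{-\eps}. \]

\begin{lemma}\label{lem:contract}
Fix a zone and a state $\xi$, and write $\xi'$ for the state reached by a step.
Then
\[ \sum_{\text{steps from }\xi}z_1^{\,\mathrm{cost}}\,\psi(\xi')
\le\eta\,\psi(\xi), \]
unless the steps are exceptional. In that case the bound holds with $2$ in place
of $\eta$.
\end{lemma}
\begin{proof}
We have $\frac75z_1=\frac7{13}$ and $\sum_{a\ge1}(7/13)^a=7/6$. Hence
\[ A_1:=\sum_{(a,b)\ne(0,0)}\Bigl(\frac7{13}\Bigr)^{a+b}5^{-\ind_{ab>0}}
=2\cdot\frac76+\frac15\Bigl(\frac76\Bigr)^2=\frac{469}{180}. \]
The following table lists the ratio of the sum to $\psi(\xi)$ in every case.
\[
\begin{array}{l|c|l|c}
\text{state}&\omega&\text{ratio}&\text{upper bound}\\ \hline
o&2&z_1^2(1+A_1)&0.534\\
o&1&z_1(1+A_1)&1.387\\
\text{exactly one of $X,Y$ is }0&1&\frac57\,z_1(1+A_1)&0.991\\[2pt]
\text{exactly one of $X,Y$ is }0&2\chi&\frac57\,(1+z_1^2A_1)&0.990\\[2pt]
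X,Y>0,\ \eps=0&2\chi&\frac{25}{49}\,(1+z_1^2A_1)&0.707\\[2pt]
X,Y>0,\ \eps=1&2\chi&\frac{125}{49}\,z_1^2A_1&0.984
\end{array}
\]
The second row is the exceptional case.
\end{proof}

Fix the zones of $m$ steps and an index $j\le m$. Applying the lemma once for
each step, starting with the last, we obtain
\begin{equation}\label{eq:iterate}
\sum z_1^{\,\mathrm{cost}}\,\psi(\text{final state})\le2\eta^{m-1},
\end{equation}
where the sum is over the paths of $m$ steps in which no step other than the
$j$th is exceptional.

\begin{corollary}\label{cor:converge}
We have $P(z_1,1.005)<\infty$ and $E(z_1)<\infty$.
\end{corollary}
\begin{proof}
In a block only the first step is exceptional, the final state has $\psi=1$, and
$\alpha$ is at most the number of steps. By Lemma \ref{lem:cost}(1) and
\eqref{eq:iterate},
\[ P(z_1,1.005)\le\sum_{m\ge1}2\eta^{m-1}(1.005)^m<\infty. \]
In the path of an element of $\EE$, an exceptional step starts at a central cut,
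so there is at most one. Given $m$, there are at most $m^3$ choices for $p$, $q$
and $j$. By Lemma \ref{lem:cost}(2),
\[ E(z_1)\le z_1^{-2}\sum_{m\ge1}2m^3\eta^{m-1}<\infty. \qedhere \]
\end{proof}

\subsection{The Critical Point}
Let
\[ Q(z,x)=1-z-zx-z^2(x+x^{-1})+z^3. \]
Then $Q(z,1)=(1+z)(1-3z+z^2)$ has a simple root at $z_0$. For real $x$ near $1$,
let $\zeta(x)$ be the analytic solution of $Q(\zeta(x),x)=0$ with
$\zeta(1)=z_0$.

\begin{proposition}\label{prop:critical}
For all real $x$ sufficiently close to $1$ we have $P(\zeta(x),x)=1$. In
particular, $P(z_0)=1$.
\end{proposition}
\begin{proof}
Write $z=\zeta(x)$, and put
\[ A=\frac1{zx}-1,\qquad \nu=1+z^2A,\qquad \kappa=\frac{\nu-1}{\nu},\qquad
\varphi(X,Y,\eps)=\nu^Y\kappa^{\eps}. \]
At $x=1$ we have $\nu=\sqrt5-1<7/5$ and $0<\kappa=0.190\ldots<1/5$. So for $x$
close to $1$ we have $0<\varphi\le\psi$, $z<z_1$, $z\nu<1$ and $x\le1.005$.

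We first claim that
\begin{equation}\label{eq:A}
\sum_{(a,b)\ne(0,0)}z^{a+b}\nu^b\kappa^{\ind_{ab>0}}=A.
\end{equation}
With $S=z/(1-z)$, the left side is $S+(1+\kappa S)\,z\nu/(1-z\nu)$. So
\eqref{eq:A} is equivalent to
\[ (A-S)(1-z\nu)=z\bigl(\nu+(\nu-1)S\bigr), \]
which simplifies to $A-z=z\nu(1+A)$. Since $z(1+A)=1/x$, this says that
$x(A-z)-\nu=0$. Substituting for $A$ and $\nu$ gives $x(A-z)-\nu=Q(z,x)/z$,
which proves the claim.

Now place all steps in the middle zone. Give a step the weight
$z^{\mathrm{cost}}$, multiplied by $x$ if it is taken from a state with $Y=0$.
By \eqref{eq:A}, the weighted sum of $\varphi(\xi')$ over the steps from
$\xi=(X,Y,\eps)$ equals
\[
\begin{cases}
zx(1+A)=1&\text{if }Y=0,\\
\nu^{Y-1}(1+z^2A)=\nu^Y&\text{if }Y>0,\ \eps=0,\\
\nu^{Y-1}z^2A=\nu^Y\kappa&\text{if }Y>0,\ \eps=1.
\end{cases}
\]
In each case this is $\varphi(\xi)$.

Start from $\varphi(o)=1$ and apply this identity $m$ times, stopping each path
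when it returns to $o$. By Lemma \ref{lem:cost}(1),
\[ 1=\sum_{B\text{ with at most $m$ leaves}}z^{|B|}x^{\alpha(B)}+R_m. \]
Here $R_m$ is the weighted sum of $\varphi(\text{final state})$ over the paths
of $m$ steps that have not returned. Since $\varphi\le\psi$, the bound
\eqref{eq:iterate} gives $0\le R_m\le2\eta^{m-1}(1.005)^m$, which tends to $0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rare}}\label{sec:rare}
Every $f\in F$ satisfies $f(0)\le0$ or $f^{-1}(0)\le0$, and inversion preserves
length. It is therefore enough to count the set $\mathcal B$ of elements $f$
with $f(0)\le0$ that are not conjugate to an element of $\MM$.

Let $f\in\mathcal B\setminus\EE$. Write $f=gwh$ as in Lemma \ref{lem:split}, and
put $r=|g|+|h|$. Suppose that $w$ has at least $2r+2$ blocks. Then $w=uv$, where
$u$ and $v$ have at least $r+1$ blocks each. The element $f=guvh$ is conjugate
to $v(hg)u$, which lies in $\MM$ by Lemma \ref{lem:absorb}. This is a
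contradiction, so $w$ has at most $2r+1$ blocks.

The function $P$ is continuous on $[0,z_1]$, and $P(z_0)=1$. Hence we can choose
$z_2\in(z_0,z_1)$ with $z_2P(z_2)^2<z_1$. Since $P(z_2)>1$, we obtain
\begin{align*}
\sum_{f\in\mathcal B}z_2^{|f|}
&\le E(z_2)+\sum_{g,h\in\EE}z_2^{\,r}\sum_{i=0}^{2r+1}P(z_2)^i\\
&\le E(z_2)+P(z_2)\sum_{g,h\in\EE}(2r+2)\bigl(z_2P(z_2)^2\bigr)^{r},
\end{align*}
where again $r=|g|+|h|$. The last sum is at most a constant times $E(z_1)^2$,
which is finite by Corollary \ref{cor:converge}. The theorem follows with
$\theta_0=1/z_2$. \qed

\subsection{Conclusion of the Proof}
A \emph{necklace} is a nonempty word in the blocks, taken up to cyclic shift.
Its length is the sum of the lengths of its blocks. Let $N(n)$ be the number of
necklaces of length $n$, and let $N_{\rm prim}(n)$ be the number of these that
are not proper powers.

\begin{proof}[Proof of Theorem \ref{thm:main}]
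By Proposition \ref{prop:conj} and Theorem \ref{thm:rare}, for $n\ge1$,
\begin{equation}\label{eq:cN}
c(n)=2N(n)+O(\theta_0^n),\qquad
c_{\rm prim}(n)=2N_{\rm prim}(n)+O(\theta_0^n).
\end{equation}
Let $T_n$ be the coefficient of $z^n$ in $zP'(z)/(1-P(z))$. It counts the words
of length $n$, each weighted by the length of its first block. A necklace that
is a power of a primitive necklace of length $e$ contributes exactly $e$ to this
count. Hence
\begin{equation}\label{eq:necklace}
T_n=\sum_{e\mid n}eN_{\rm prim}(e),\qquad N(n)=\sum_{e\mid n}N_{\rm prim}(e).
\end{equation}

The series $P$ is analytic in $|z|<z_1$ and has nonnegative coefficients. Its
coefficient of $z$ is positive, because $x_0$ is a block. Since $P(z_0)=1$, the
only zero of $1-P$ in $|z|\le z_0$ is $z_0$, and this zero is simple. Fix
$R\in(z_0,z_1)$ such that $1-P$ has no other zero in $|z|\le R$. The principal
part of $zP'/(1-P)$ at $z_0$ is $1/(1-\gamma z)$, so
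\[ T_n=\gamma^n+O(R^{-n}). \]
The terms with $e<n$ in either sum of \eqref{eq:necklace} have $e\le n/2$, and
they add up to $O(\gamma^{n/2})$. Thus both $N(n)$ and $N_{\rm prim}(n)$ equal
$\gamma^n/n+O(R^{-n}+\gamma^{n/2})$. By \eqref{eq:cN}, the theorem holds with
$\theta=\max(\theta_0,1/R,\sqrt\gamma)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) By Theorem \ref{thm:main}, the function
$\sum_nc(n)z^n+2\log(1-\gamma z)$ is analytic in $|z|<1/\theta$. So the series
grows logarithmically as $z\uparrow z_0$. An algebraic function cannot do this,
because it has a Puiseux expansion at $z_0$.

(2) The number of elements of length $n$ in $\MM$ is the coefficient of $z^n$ in
$1/(1-P)$, which is $\Theta(\gamma^n)$. By Lemma \ref{lem:split}, the number of
all elements of length $n$ is at most the coefficient of $z^n$ in
$2E+2E^2/(1-P)$. This is $O(\gamma^n)$, since $E$ is analytic in $|z|<z_1$. On
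the other hand, $\sum_{i\le n}c(i)=\Theta(\gamma^n/n)$ by Theorem
\ref{thm:main}.
\end{proof}

\section{Distribution of the Exponent Sum}\label{sec:clt}
In this section we repeat the necklace count while keeping track of $\alpha$.

\begin{proof}[Proof of Theorem \ref{thm:clt}]
Let $T_n(x)$ be the coefficient of $z^n$ in $z\,\partial_zP(z,x)/(1-P(z,x))$,
and let $R$ be as above. By Corollary \ref{cor:converge} and Rouch\'e's theorem,
for real $x$ close to $1$ the function $1-P(\cdot,x)$ has exactly one zero in
$|z|\le R$, and it is bounded away from $0$ on $|z|=R$. By Proposition
\ref{prop:critical} this zero is $\zeta(x)$. Hence, uniformly for such $x$,
\[ T_n(x)=\zeta(x)^{-n}+O(R^{-n}). \]

Fix $s\in\R$ and take $x=e^{s/\sqrt n}$. A primitive necklace of length $n$
contributes $nx^{\alpha}$ to $T_n(x)$. Every class of length $n$ has
$|\alpha|\le n$, and so $x^{|\alpha|}\le e^{|s|\sqrt n}$. The non-primitive
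necklaces and the classes that miss $\MM\cup\MM^{-1}$ number $O(\theta^n)$ in
all, so their contribution is negligible. Inversion preserves $|\alpha|$.
Writing $\lambda(s)=-\log\zeta(e^s)$, we conclude that
\[ \mathbb E\,e^{s|\alpha(K_n)|/\sqrt n}
=(1+o(1))\exp\bigl(n\lambda(s/\sqrt n)-n\lambda(0)\bigr). \]
By Taylor's formula, the moment generating function of
$(|\alpha(K_n)|-\lambda'(0)n)/\sqrt n$ converges to $e^{\lambda''(0)s^2/2}$ for
every real $s$. This implies convergence in distribution to $N(0,\lambda''(0))$.

It remains to compute the two derivatives. Let
$G(\lambda,s)=Q(e^{-\lambda},e^s)$. At the point $(\log\gamma,0)$, and with
$z=z_0$, the partial derivatives are
\begin{gather*}
G_s=-z,\qquad G_{ss}=-z-2z^2,\qquad G_{\lambda s}=z,\\
G_\lambda=2z+4z^2-3z^3,\qquad G_{\lambda\lambda}=-2z-8z^2+9z^3.
\end{gather*}
Differentiating $G(\lambda(s),s)=0$ twice and using $z^2=3z-1$, we find
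\begin{align*}
\lambda'(0)&=\frac1{5(1-z)}=\frac{1+\sqrt5}{10}=\mu,\\
\lambda''(0)&=\mu\bigl(1+2z-2\mu+\mu^2(2+8z-9z^2)\bigr)
=\frac{34\sqrt5-15}{125}=\sigma^2.\qedhere
\end{align*}
\end{proof}

\section{Conclusions}\label{sec:conclusions}
Our results describe all conjugacy classes of $F$ outside an exponentially small
set. That set includes every class of maps with a fixed point, and in particular
every class in the commutator subgroup. We do not know the growth rate of either
family. Finding it would be a step towards the best value of $\theta$, and
towards deciding whether the conjugacy growth series is D-finite.

The conjectures of \cite{CEH} remain open for $F$ with other generating sets.
Lemma \ref{lem:absorb} carries over, with a different constant, but we have no
substitute for Theorem \ref{thm:BB}. It would also be interesting to know
whether an estimate of the form $\gamma^n/n$, with a suitable base, holds for
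the generalized Thompson groups $F(p)$, or for $T$ and $V$.

\end{document}
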